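\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\allowdisplaybreaks[4]

\newcommand{\rr}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\dv}{{\rm div}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Or}{{\rm O}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\br}{\langle r\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
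\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newenvironment{rmk}{\begin{remark} \em}{\end{remark}}

\begin{document}

\title[]{Stability of some non-K\"ahler conical singularities of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $k\geq 3$ and all large $n$ we construct an asymptotically conical, non-K\"ahler shrinking Ricci soliton on the tautological bundle of the Grassmannian of oriented $k$-planes in $\rr^n$. We prove that it is strictly linearly stable if $k\leq 6$, and that its quotient by a free involution is strictly linearly stable for every $k$. We also prove that each of these stable solitons models a singularity of the Ricci flow for an open set of initial metrics on a closed manifold.
\end{abstract}

\maketitle

\section{\bf Introduction}

In this paper we construct new shrinking Ricci solitons and show that they are stable, first for the second variation of Perelman's $\nu$-entropy and then under the Ricci flow. It follows that a singularity of the Ricci flow which survives all small perturbations of the initial metric can be conical without being K\"ahler.

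Recall that a complete Riemannian manifold $(M,g)$ is a gradient shrinking Ricci soliton, or {\em shrinker}, if $\Ric+\Hess f=\Lambda g$ for a function $f$ and a constant $\Lambda>0$. Einstein metrics with positive Einstein constant are the case of constant $f$. Shrinkers model the Type I singularities of the Ricci flow. Cao, Hamilton and Ilmanen \cite{CHI04} proposed to use the second variation of $\nu$ to single out those which can occur for generic initial metrics. By \cite{CZ24}, the second variation is governed by the operator
$$\Delta_f+2\mathring R,\qquad \Delta_f=\Delta-\nabla_{\nabla f},\quad (\mathring Rh)_{ij}=\sum R_{ikjl}h^{kl},$$
acting on symmetric $2$-tensors with $\dv_fh:=e^f\dv(e^{-f}h)=0$. The Ricci tensor is such a tensor. It is an eigentensor with eigenvalue $2\Lambda$, and it accounts for a change of scale.

\begin{defn}\label{def}
A shrinker $(M,g,f)$ with bounded curvature is

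\noindent{$($a$)$} strictly $\nu$-linearly stable if the multiples of $\Ric$ are the only eigentensors of $\Delta_f+2\mathring R$ in $L^2(e^{-f})$ which have a nonnegative eigenvalue and satisfy $\dv_fh=0$;

\noindent{$($b$)$} a stable singularity model if some closed manifold $X$ has a nonempty $C^3$-open set of metrics with the following property. The Ricci flow $g(t)$ starting at any of them has a Type I singularity at a finite time $T$, and there are points $x_t$ such that $(X,(T-t)^{-1}g(t),x_t)$ converges smoothly to a multiple of $(M,g)$ as $t\to T$.
\end{defn}

Much of the literature shows that special geometry does not lead to stability. C.~Wang and M.~Wang \cite{WW} proved the instability of many Einstein manifolds with real Killing spinors, including the Stiefel manifolds $\SO(n)/\SO(n-2)$. They used both transverse traceless tensors and eigenfunctions with eigenvalue below $2\Lambda$; see also \cite{SWW22}. Compact K\"ahler shrinkers with $h^{1,1}>1$ are unstable \cite{HM11}, and so is the noncompact K\"ahler shrinker of Bamler, Cifarelli, Conlon and Deruelle \cite{NO25b}. Stable Einstein manifolds are found among the symmetric spaces \cite{Koi80}, \cite{CH15} and other homogeneous spaces (see the survey \cite{SS25}). For compact shrinkers, strict linear stability implies dynamical stability \cite{Kr15}.

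Local singularities are modelled on noncompact shrinkers, and here very few stable examples are known. Apart from cylinders, the basic one is the K\"ahler blowdown soliton of Feldman, Ilmanen and Knopf \cite{FIK03}. Its linear stability in dimension four was proved by Naff and Ozuch \cite{NO25a}. Non-K\"ahler asymptotically conical shrinkers were constructed by Angenent and Knopf \cite{AK22}, and a compact non-K\"ahler one by Buttsworth and Wood \cite{BW26}. Stolarski \cite{Sto22} showed that every asymptotically conical shrinker models a singularity of {\em some} closed Ricci flow. We are not aware of any non-K\"ahler conical shrinker that has been shown to be stable.

Let $\widetilde M_{k,n}$ be the total space of the tautological bundle over the Grassmannian of oriented $k$-planes in $\rr^n$. It is simply connected, and $\Or(n)$ acts on it with cohomogeneity one. Let $M_{k,n}$ be its quotient by the free involution which reverses the orientation of the plane and changes the sign of the vector. This is a rank $k$ vector bundle over the Grassmannian of unoriented planes.

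\begin{thm}\label{main}
Let $k\geq3$ and let $n$ be sufficiently large in terms of $k$.

\noindent{$($a$)$} $\widetilde M_{k,n}$ carries a complete $\Or(n)$-invariant shrinker which is asymptotically conical, is not K\"ahler, and descends to $M_{k,n}$.

\noindent{$($b$)$} On $M_{k,n}$ this shrinker is strictly $\nu$-linearly stable.

\noindent{$($c$)$} If $3\leq k\leq6$, it is strictly $\nu$-linearly stable on $\widetilde M_{k,n}$ as well.
\end{thm}

The proof is given in sections \ref{approx}--\ref{linear}. In section \ref{flow} we prove

\begin{thm}\label{nonlinear}
A non-flat asymptotically conical shrinker which is strictly $\nu$-linearly stable is a stable singularity model.
\end{thm}

\begin{cor}
For every $k\geq3$ there is a closed manifold with an open set of metrics whose Ricci flows develop a Type I singularity modelled on a non-K\"ahler conical shrinker on a vector bundle of rank $k$.
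\end{cor}

We use $1/n$ as a small parameter. Quotients of intersections of quadrics solve the soliton equation to leading order. At the next order there is a finite-dimensional obstruction, which is the gradient of an explicit quartic polynomial $\Phi$. Critical points of $\Phi$ give shrinkers. The Hessian of $\Phi$ then determines the sign of the eigenvalues of order $1/n$, and these are the only ones in doubt. Our argument gives no explicit bound on $n$.

Several of our tools are borrowed. Expansions in the inverse dimension are familiar in general relativity \cite{EST13}. Section \ref{gauss} is a version of the harmonic approximation of semiclassical analysis \cite{Sim83}. The proof of Theorem \ref{nonlinear} follows the topological method of \cite{Sto22}; the point is that, for a stable shrinker, all free parameters can be taken to be diffeomorphisms and scalings.

\section{\bf Approximate solitons on intersections of quadrics}\label{approx}

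Throughout, $k\geq3$ is fixed, $\ep=1/n$, and constants are independent of $n$. For matrices or operators we write $S\circ T=\frac12(ST+TS)$.

\subsection{The metrics $g_A$}
Let $\JJ$ be the space of symmetric $k\times k$ matrices, with inner product $\tr(ST)$. Fix $p\geq1$ and put $W=\rr^{p\times k}$. A {\em parameter} is a pair $A=(a,d)$ of symmetric $p\times p$ matrices. For $S\in\JJ$ with trace-free part $S_0$, define a symmetric operator on $W$ by
$$A_SY=aYS_0+\tfrac1k(\tr S)\,dY.$$
Since $k\geq 3$, the maps $S\mapsto A_S$ are exactly the $\SO(k)$-equivariant linear maps $\JJ\to\Sym(W)$. Define $A(Y)\in\JJ$ by $\tr(SA(Y))=\langle A_SY,Y\rangle$.

Write $x\in\rr^{(n+1)\times k}$ as $(X,Y)$, where $Y$ consists of the last $p$ rows, and set
$$\widehat M(A)=\{X^TX+A(Y)=I\},\qquad M(A)=\widehat M(A)/\SO(k).$$
Here $\SO(k)$ acts on the right. Where $G(Y):=I-A(Y)$ is positive definite, $M(A)$ is smooth, and the Euclidean metric induces a metric $g_A$ on it. We put $f_0=\frac12|x|^2$. Writing $X=X_0G(Y)^{1/2}$ with $X_0^TX_0=I$ identifies this region with an open subset of a homogeneous vector bundle with fibre $W$. The bundle does not depend on $A$, and we use it to compare different parameters.

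If $p=1$ we write $Y=y$, $r=|y|$ and $\br=(1+r^2)^{1/2}$. Then $A(y)=a\,y^Ty+\frac{d-a}{k}r^2I$. For $d<a<0$ this is negative definite away from $0$, so $M(A)=\widetilde M_{k,n}$. Moving $m$ rows from $X$ to $Y$ gives a second description of the same manifold:
\begin{equation}\label{enlarge}
M(A)=M(A^{(m)}),\qquad A^{(m)}=(\diag(I_m,a),\diag(I_m,d)).
\end{equation}
For $p>1$ we only use a fixed small ball $|Y|<\delta_0$.

We call a tensor {\em invariant} if it is invariant under $\Or(n+1-p)$ acting on $X$. The tangent space splits orthogonally as $\BB\oplus\ZZ$, where $\BB=\{(w,0):X^Tw=0\}$ and $\ZZ\cong W$. An invariant symmetric $2$-tensor $h$ preserves this splitting. It is determined by smooth equivariant {\em components} $\gamma(Y)\in\JJ$ and $B(Y)\in\Sym(W)$, where
$$h(w,w)=\tr(w\gamma w^T)\ \text{ on }\BB,\qquad h=B\ \text{ on }\ZZ.$$
Invariant vector fields are equivariant vector fields on $W$.

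The same components define tensors for every $n$. For an invariant metric, the manifold for $n$ is totally geodesic in the one for $n+1$. Hence curvature tensors and covariant derivatives have operator norms bounded independently of $n$. A trace over a pair of indices has components which are affine in $n$, and the coefficient of $n$ is the trace over the $k$ new directions. In particular the soliton operator splits as
$$\EE(g,V):=\ep\Ric(g)+\tfrac12\Lie_Vg-g=\EE_0(g,V)+\ep\EE_1(g),$$
where $\EE_0$ and $\EE_1$ act on components and do not depend on $n$.

\subsection{The obstruction}
By equivariance, $\gamma(Y)=\gamma_0I+\gamma_2(Y)+O(|Y|^3)$, where $\gamma_0\in\rr$ and $\gamma_2$ is a parameter. Also $B(0)$ is left multiplication by a symmetric matrix. So we can define a parameter $\ell_A(h)$ by
\begin{equation}\label{ell}
\ell_A(h)_S=-(\gamma_2)_S-(B(0)-\gamma_0)\circ A_S.
\end{equation}
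Clearly $\ell_A(g_A)=0$. The derivative $\partial_bg_A$ in the direction of a parameter $b$ has $\gamma_0=0$, $\gamma_2=-b$ and $B=O(|Y|^2)$, so $\ell_A(\partial_bg_A)=b$.

The linear part at $0$ of an invariant vector field $Z$ is $Y\mapsto\zeta Y$ for a $p\times p$ matrix $\zeta$. Then $\Lie_Zg_A$ has $\gamma_0=0$, $(\gamma_2)_S=-A_S\zeta-\zeta^TA_S$ and $B(0)=\zeta+\zeta^T$. Therefore
\begin{equation}\label{gauge}
\ell_A(\Lie_Zg_A)=[A,\zeta^-],\qquad\zeta^-=\tfrac12(\zeta-\zeta^T),
\end{equation}
where the commutator is applied to both $a$ and $d$. In particular $\ell_A$ vanishes on Hessians of invariant functions.

Put $K=\frac12k(k-1)$ and $D=\frac12(k-1)(k+2)$. Define a parameter $\beta(A)=(\beta_a,\beta_d)$ by
\begin{equation}\label{beta}
\begin{split}
k\beta_a&=-dad-d^2\circ a+4a\circ d-\tfrac{k^2+2k-4}{2}a^3+\tfrac{(k+4)(k-2)}2a^2+\tfrac{k(k-2)}2(a-1),\\
k\beta_d&=-2d^3+2d^2+2K(d-1)-D(ada+a^2\circ d-2a^2).
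\end{split}
\end{equation}
For the inner product $D\,\tr(aa')+\tr(dd')$, the map $k\beta$ is the gradient of
\begin{align*}
\Phi={}&\tr\Big(-\tfrac12d^4+\tfrac23d^3+K(d-1)^2\Big)-\tfrac D2\tr\big(adad+a^2d^2-4a^2d\big)\\
&+D\,\tr\Big(-\tfrac{k^2+2k-4}8a^4+\tfrac{(k+4)(k-2)}6a^3+\tfrac{k(k-2)}4(a-1)^2\Big).
\end{align*}

\begin{prop}\label{obstruction}
We have $\EE_0(g_A,\nabla f_0)=0$ and $\ell_A(\EE_1(g_A))=-\beta(A)$.
\end{prop}

\begin{proof}
Sums below run over an orthonormal basis of $\JJ$. We will use
$$\sum U^2=k_1I,\qquad \sum USU=\tfrac12(S+(\tr S)I),\qquad k_1=\tfrac12(k+1).$$
Let $Q_S(X,Y)=(XS,A_SY)$. The vectors $N_S=Q_Sx$ span the normal space of $\widehat M(A)$. They satisfy $\langle x,N_S\rangle=\tr S$, and their Gram matrix is
$$\Gamma_{ST}=\tr(ST)+\langle(A_S\circ A_T-A_{S\circ T})Y,Y\rangle.$$
Write $q_S$ for the compression of $Q_S$ to the tangent space. The second fundamental form is $-\sum\Gamma^{ST}q_SN_T$. So on $\widehat M(A)$ the Gauss equation gives
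\begin{equation}\label{gausseq}
\Hess f_0=g-\sum\Gamma^{ST}(\tr S)q_T,\qquad
\Ric=\sum\Gamma^{ST}\big((\tr Q_S-t(S))q_T-q_Sq_T\big),
\end{equation}
where $t(S)=\sum\Gamma^{UV}\langle Q_SN_U,N_V\rangle$ and $\tr Q_S=(n+{\rm const})\tr S$.

By O'Neill's formula \cite[9.36]{Bes87}, the Ricci tensor of $M(A)$ is the horizontal part of this Ricci tensor plus $\mathsf S+\Hess\log v$. Here $v$ is the volume of the orbits, and $\mathsf S(u,u)=2|\mathsf A_u|^2+|\mathsf Tu|^2$ in terms of O'Neill's tensors. The last two terms have components independent of $n$. Hence so does $\Ric+n\Hess f_0-ng$, which proves the first claim.

We may discard Hessians and multiples of $g-\Hess f_0$, since $\ell_A$ vanishes on them. We have
$$\langle Q_SN_U,N_V\rangle=\tr(SUGV)+\langle A_SA_UY,A_VY\rangle.$$
It follows that $t(S)=k_1\tr S+\langle t_2(S)Y,Y\rangle+O(|Y|^4)$, where
$$t_2(S)=\sum(A_UA_SA_U-A_{USU})-\Theta_S,\qquad\Theta_S=\sum(A_U\circ A_{S\circ U}-A_{U\circ(S\circ U)}).$$
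So what remains of (\ref{gausseq}) is $-\sum\Gamma^{ST}(\langle t_2(S)Y,Y\rangle q_T+q_Sq_T)+O(|Y|^4)$. This tensor has
$$\gamma_0=-k_1,\qquad(\gamma_2)_S=\Theta_S-t_2(S),\qquad B(0)=-\sum A_U^2.$$
Since $2\sum U\circ(S\circ U)=k_1S+\sum USU$, its image under $\ell_A$ is
\begin{equation}\label{part1}
\sum\big(A_UA_SA_U+A_U^2\circ A_S-2A_U\circ A_{S\circ U}\big).
\end{equation}

Next let $\xi_i$ be an orthonormal basis of $\mathfrak{so}(k)$, and put $P_{ij}=-\xi_i\circ\xi_j$. The Gram matrix of the corresponding Killing fields is
$$L_{ij}=\delta_{ij}+\tr\big(P_{ij}(Y^TY-A(Y))\big).$$
The tensor $\mathsf S$ has $\gamma=2\sum L^{ij}P_{ij}$ and $\gamma_0=B(0)=k-1$. One computes
$$P(S):=\sum\tr(SP_{ij})P_{ij}=\tfrac14\big((k-2)S+(\tr S)I\big).$$
Thus $\ell_A(\mathsf S)_S$ is the operator $Y\mapsto-2(A_{P(S)}Y-YP(S))$.

Finally, let $S$ be trace-free and let $U$ run over an orthonormal basis of the trace-free matrices. Then
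$$\sum U^2=\tfrac DkI,\qquad\sum USU=\tfrac{k-2}{2k}S,\qquad\sum U\circ(S\circ U)_0=\tfrac{(k+4)(k-2)}{4k}S.$$
Add $\ell_A(\mathsf S)$ to (\ref{part1}) and evaluate on trace-free $S$ and on $S=I$. This gives $-\beta_a$ and $-\beta_d$ respectively.
\end{proof}

\subsection{A zero of $\beta$}
For $p=m+1$, a parameter splits into an $m\times m$ block, a last diagonal entry, and $m$ {\em mixed} entries. Each entry is a pair of numbers. We write $\beta'$ for the derivative of $\beta$, which is self-adjoint.

\begin{lem}\label{zero}
For $p=1$, $\beta$ has a zero $A_*=(a,d)$ with $d<a<0$ at which $\beta'$ is negative definite. For every $m$, $\beta'(A_*^{(m)})$ preserves the above splitting and is negative definite on the unmixed entries. If $k\leq6$, it is negative semidefinite, and its kernel is $\{[A_*^{(m)},\zeta]:\zeta^T=-\zeta\}$.
\end{lem}

\begin{proof}
For $p=1$ we have $k\beta_d=2(d-1)(K-d^2-Da^2)$. So $\beta_d$ vanishes on the arc
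$$a=-s,\qquad d=-\sqrt{K-Ds^2},\qquad0<s<s_1:=\sqrt{(k-1)/(k+1)},$$
on which $d<a<0$. Along this arc $k\beta_a$ equals
$$\psi(s)=-\tfrac{k^2}2(1-s)^2(1+s)+(k-4)s^2+k+4s\sqrt{K-Ds^2}.$$
We have
$$\psi(0)=k-\tfrac{k^2}2<0,\qquad\psi(s_1)=\tfrac{k^2(1+s_1)}{k+1}>0,\qquad\psi'(0)>0,$$
and $\psi'''=-3k^2-12DK^2(K-Ds^2)^{-5/2}<0$. So $\psi'$ changes sign at most once. Hence $\psi$ has a unique zero $s_*$, and $\psi'(s_*)>0$. At this point the diagonal entry $k\partial_d\beta_d=-4d(d-1)$ is negative. Its Schur complement is $-\psi'(s_*)<0$. So $\beta'$ is negative definite.

At a diagonal parameter, $\beta'$ acts separately on each matrix entry. At $a=d=1$, formula (\ref{beta}) gives $\beta=0$ and $\beta'=-2$, which takes care of the $m\times m$ block.

On a mixed entry, $\beta'$ is a self-adjoint $2\times2$ matrix. Since $\beta$ is equivariant under conjugation, this matrix annihilates the vector $(a-1,d-1)$, which is the mixed entry of a commutator. Differentiating (\ref{beta}) shows that the mixed entry of $k\beta_d$ has derivative
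$$D\big(-(1+ad)-\tfrac12(a+1)(d+1)+2(a+1)\big)=-\tfrac D2(d-1)(3a+1)$$
in the $a$-direction. So its derivative in the $d$-direction is $\frac D2(3a+1)(a-1)$. Therefore the second eigenvalue is negative exactly when $s_*<\frac13$. Now
$$27\psi(\tfrac13)=-8k^2+30k-12+12\sqrt{(k-1)(4k-1)},$$
and this is positive for $k=3,4,5,6$.
\end{proof}

\section{\bf The linearized equation in large dimension}\label{linearized}

For a pair $(g,V)$ put $\DD=\ep\Delta-\nabla_V$ and $\LL=\DD+2\ep\mathring R$. For a background metric $g$, let $\mathsf w(\tilde g;g)={\rm tr}_{\tilde g}(\nabla^g-\nabla^{\tilde g})$ be the DeTurck vector field. If $V$ is a gradient, the linearization of $\tilde g\mapsto\EE(\tilde g,V+\ep\mathsf w(\tilde g;g))$ at $g$ is
\begin{equation}\label{deturck}
h\longmapsto-\tfrac12\LL h+\EE(g,V)\circ h.
\end{equation}

Fix a cutoff function $\chi(|Y|)$ supported in $|Y|<\delta_0<1$ and equal to $1$ near $0$. For a parameter $b$ and a symmetric matrix $\zeta$, put
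$$\tau(b)=\chi\,\partial_bg_A,\qquad\omega(\zeta)=\tfrac12\Lie_{\chi\zeta Y}g_A.$$

Suppose that $p=1$ and $d<a<0$. Since $G(y)/r^2=r^{-2}I-A(y/r)$, the metric has the form $g_A=\alpha_0\,dr^2+r^2\sum\alpha_jg_j$ for $r\geq1$. The $\alpha_j$ are positive smooth functions of $r^{-2}\in[0,1]$. Likewise $\nabla f_0=r\partial_r+O(r^{-1})$. For $r\geq1$ we take components in radially parallel orthonormal frames.

We say that an invariant tensor $e$ {\em decays} if its components satisfy $\partial_r^ie=O(r^{-2-i})$ for all $i\geq 0$. We call $h$ {\em conical} if $r\partial_rh$ decays. If $h$ is small and conical, then $\EE(g_A+h,\nabla f_0)$ decays. We also use the norms
\begin{align*}
\|h\|_\XX&=\|h\|_{C^{2,1/2}(r\leq2)}+\sup_{r\geq1}\big(|h|+r^3|\partial_rh|+r^2|\partial_r^2h|\big),\\
\|e\|_\YY&=\|e\|_{C^{0,1/2}(r\leq3)}+\sup_{r\geq1}r^2|e|,
\end{align*}
which are computed from the components. In $\|h\|_\XX$ we also include the $C^{2,1/2}$ norm on $2\leq r\leq 3$.

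\subsection{The transport operator}
At $(g_A,\nabla f_0)$ write $\LL=L_0+\ep L_1$ on components.

\begin{lem}\label{transport}
We have $\ell_A\circ L_0=0$. Every invariant tensor $e$, defined on a ball or, if $p=1$, on all of $M(A)$, can be written as
$$e=L_0h+\omega(\zeta)+\tau(\ell_A(e)).$$
Here $(h,\zeta)$ depends linearly on $e$ and smoothly on $A$. If $p=1$ and $e$ decays, then $h$ is conical.
\end{lem}

\begin{proof}
We first compute the coefficient of $n$ in $\Delta h$. It is the sum of $\nabla^2_{w,w}h$ over the $k$ new directions $w\in\BB$.

By invariance, the $\ZZ$-component of $\nabla_ww'$, for $w,w'\in\BB$, depends only on $w^Tw'$. It is $O(|Y|)$, because $\{Y=0\}$ is totally geodesic. It follows that $\nabla_wh$ is algebraic in $h$, of size $O(|Y||h|)$, and nonzero only on pairs in $\BB\times\ZZ$. Hence $\nabla^2_{w,w}h$ is the derivative of $h$ along $-(\nabla_ww)^\ZZ$ plus an algebraic term of size $O(|Y|^2|h|)$. The algebraic term does not contribute to the $\gamma$-component, because $w^Tw'=0$ for the old directions $w'$.

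The mean curvature vector of $\widehat M(A)$ is $-nx^\perp+O(1)$, so $\DD Y=-Y+O(\ep)$. Therefore the first order terms of $L_0$ add up to minus the covariant derivative along the Euler field $Y\cdot\partial$. This derivative differs from $Y\cdot\partial$ by a term which vanishes at $0$ and acts on $\gamma$ by a commutator.

By the Gauss equation, the coefficient of $n$ in $\mathring Rh$ is $\sum\Gamma^{ST}\tr(\gamma S)q_T$. O'Neill's terms do not contribute to it, since $\mathsf A_w$ vanishes on the old horizontal directions.

Altogether $L_0=-Y\cdot\partial+C(Y)$ with $C$ smooth, and
\begin{equation}\label{L0}
\gamma(L_0h)=-Y\cdot\partial\gamma+2\Gamma^{-1}\gamma+[O(|Y|),\gamma],\qquad C(0)(\gamma,B)=(2\gamma,2A_\gamma).
\end{equation}
So the data of $L_0h$ which enter (\ref{ell}) are $2\gamma_0$, $\,-2\gamma_0(A_S\circ A_I-A_S)$ and $2\gamma_0A_I$. Hence $\ell_A(L_0h)=0$.

To solve the equation, expand in Taylor series at $0$. In degree $j$ one has to invert $C(0)-j$. This fails only on the $B$-component for $j=0$ and on the $\gamma$-component for $j=2$. The terms $\omega(\zeta)$ and $\tau(b)$ fill exactly these two cokernels, and applying $\ell_A$ shows that $b=\ell_A(e)$.

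We may thus assume that $e$ vanishes at $0$ to high order. Then $h$ is obtained by integrating the linear ordinary differential equation along the rays from $0$. The integral and all its derivatives converge at $0$.

If $p=1$, then $C$ decays for $r\geq1$. The equation $r\partial_rh=Ch-e$ and Gronwall's inequality show that $h$ is conical.
\end{proof}

\subsection{The Gaussian limit}\label{gauss}
Let $p=1$ and let $A$ range over a compact subset of $\{d<a<0\}$. Consider $\Or(n)$-invariant pairs $(g,V)$ on $M(A)$ such that
\begin{equation}\label{close}
\|g-g_A\|_\XX=O(\ep),\qquad|V-\nabla f_0|=O(\ep r\br^{-2}).
\end{equation}
The field $V$ is radial, so $V=\ep\nabla f$ for a function $f$. Let $\mu$ be the probability measure proportional to $e^{-f}d{\rm vol}_g$. From now on $|h|$ denotes the usual tensor norm, and $\|h\|$ and $(h,h')$ refer to $L^2(\mu)$. We put
$$\|h\|_1^2=\|h\|^2+\ep\|\nabla h\|^2,\qquad\QQ(h)=-(\LL h,h)=\ep\|\nabla h\|^2-2\ep(\mathring Rh,h).$$
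The curvature has operator norm $O(\br^{-2})$ and the dimension is $O(n)$. Hence
\begin{equation}\label{potential}
|\ep\mathring Rh|\leq C\br^{-2}|h|.
\end{equation}

Fix $m\geq0$ and use the description (\ref{enlarge}). Since $\Gamma\geq c\br^2$, the computation of the mean curvature above gives $\DD|Y|^2=-2|Y|^2+O(\ep)$ uniformly on $M(A)$. This estimate persists under (\ref{close}). Multiply it by $n|h|^2$, or by $ne^{\theta n|Y|^2}$, and integrate by parts. For some $\theta>0$ we obtain
\begin{equation}\label{tight}
\int n|Y|^2|h|^2d\mu\leq C\|h\|_1^2,\qquad\int e^{\theta n|Y|^2}d\mu\leq C.
\end{equation}

To an $\Or(n-m)$-invariant tensor $h$ we associate the function $u=(\sqrt n\,\gamma,B)$ of the variable $z=\sqrt n\,Y$. Let $\mu_\infty$ be the standard Gaussian measure on $W$. For equivariant $u=(u^\BB,u^\ZZ)$ put
$$\QQ_\infty(u)=\int\big(|\partial u|^2-2|u^\BB|^2\big)d\mu_\infty.$$

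\begin{lem}\label{limit}
Let $h_n$ be $\Or(n-m)$-invariant, with $\|h_n\|$ and $\QQ(h_n)$ bounded above as $n\to\infty$. After passing to a subsequence, the associated functions converge to some $u$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. Moreover $\|h_n\|\to\|u\|$ and $\QQ_\infty(u)\leq\liminf\QQ(h_n)$. The bilinear forms converge when the second argument is a fixed compactly supported function of $z$.
\end{lem}

\begin{proof}
By (\ref{potential}), $\|h_n\|_1$ is bounded. By (\ref{tight}), no mass escapes to $|z|=\infty$. In the variable $z$ the operator $\DD$ on functions converges to $\Delta-z\cdot\partial$, and $\mu$ converges to $\mu_\infty$.

Now fix a bounded set of $z$. There $|h|^2=(1+o(1))|u|^2$. The derivatives along $\BB$ contribute $O(|Y|^2+\ep)|u|^2$ to $\ep|\nabla h|^2$. The derivatives along $\ZZ$ contribute $|\partial u|^2+o(1)(|u|^2+|\partial u|^2)$. By the formula for $\mathring R$ in the proof of Lemma \ref{transport},
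$$\ep\langle\mathring Rh,h\rangle=|u^\BB|^2+o(1)|u|^2.$$
The lemma follows from Rellich's theorem and weak lower semicontinuity.
\end{proof}

The operator $-\Delta+z\cdot\partial$ has eigenvalue $j$ on the Hermite polynomials of degree $j$. There are no equivariant linear maps $W\to\JJ$. So the eigenspaces of $\QQ_\infty$ with nonpositive eigenvalue are the following:

\smallskip
\noindent{(i)} the multiples of $(I,0)$, with eigenvalue $-2$;

\noindent{(ii)} the constants $(0,\zeta)$, with $\zeta$ symmetric, with eigenvalue $0$;

\noindent{(iii)} the functions $(b(z)-\int b\,d\mu_\infty,\,0)$, with $b$ a parameter, with eigenvalue $0$.

\smallskip
\noindent By (\ref{tight}) we also have the strong limits
\begin{equation}\label{limits}
n^{-1/2}g\to(I,0),\qquad\omega(\zeta)\to(0,\zeta),\qquad\sqrt n\,\tau(b)\to(-b(z),0).
\end{equation}

\section{\bf Existence of the solitons}\label{existence}

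In this section $p=1$, and $A$ ranges over a small closed disc about the point $A_*$ of Lemma \ref{zero}. All estimates are uniform in $A$. Put $Z_0=\chi\,r\partial_r$.

We first solve the equation
$$\EE\big(g_A+h,\ \nabla f_0+\ep\mathsf w(g_A+h;g_A)+\zeta Z_0\big)=\tau(b)$$
as a formal power series in $\ep$. By Proposition \ref{obstruction} and (\ref{deturck}), the coefficient of $\ep^j$ has the form $-\frac12L_0h_j+\omega(\zeta_j)-\tau(b_j)=e_j$. Here $e_j$ decays and is determined by the earlier terms, and $e_1=-\EE_1(g_A)$. So Lemma \ref{transport} applies. Truncating at any order $N$, we obtain $(g_N,V_N)$ satisfying (\ref{close}) and a parameter $b^N$ such that
\begin{equation}\label{formal}
\|\EE(g_N,V_N)-\tau(b^N)\|_\YY=O(\ep^{N+1}),\qquad b^N=-\ep\beta(A)+\ep^2b_2(A)+\cdots.
\end{equation}
All the coefficients are smooth in $A$.

Next consider the map
\begin{equation}\label{map}
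(h,\zeta,b)\longmapsto\EE\big(g_N+h,\ V_N+\ep\mathsf w(g_N+h;g_N)+\zeta Z_0\big)-\tau(b^N+b)\ \in\YY.
\end{equation}
We restrict $h\in\XX$ to be orthogonal in $L^2(\mu)$ to $\omega(1)$ and to all $\tau(b)$. In components, (\ref{map}) is a quasilinear elliptic system on $\rr^k$ whose coefficients are affine in $\ep$. Its second derivative is therefore bounded near $0$, independently of $n$. Its linearization at $0$ is
$$\mathscr P(h,\zeta,b)=-\tfrac12\LL h+\EE(g_N,V_N)\circ h+\tfrac\zeta2\Lie_{Z_0}g_N-\tau(b).$$
Here $\EE(g_N,V_N)$ has operator norm $O(\ep\br^{-2})$.

\begin{lem}\label{inverse}
There is a constant $C_0$, independent of $N$, such that for large $n$ the operator $\mathscr P$ is invertible and $\|\mathscr P^{-1}\|\leq n^{C_0}$.
\end{lem}

\begin{proof}
Let $\mathscr P(h,\zeta,b)=e$. Assume either that $h\in\XX$, or that the equation holds on $\{r\leq R\}$, $R\geq4$, with $h=0$ on the boundary. We claim that
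\begin{equation}\label{L2}
\|h\|+|\zeta|+n^{-1/2}|b|\leq C\|e\|.
\end{equation}
If not, there is a sequence with $n\to\infty$ along which the left side equals $1$ and $\|e\|\to0$. Pairing the equation with $h$ bounds $\QQ(h)$. By Lemma \ref{limit} and (\ref{limits}), we obtain a nonzero limit $(u,\zeta,b)$ such that
$$\tfrac12\QQ_\infty(u,\cdot)+\big((b(z),\zeta),\,\cdot\,\big)=0.$$
Pairing with the kernel (ii), (iii) gives $\zeta=0$ and $b=0$. So $u$ lies in this kernel. But $u$ is orthogonal to $(0,1)$ and to all $(b(z),0)$, so $u=0$. This contradiction proves (\ref{L2}). In particular $\mathscr P$ is injective. The Dirichlet problem has index zero, so it is solvable.

We now bound the solution of the Dirichlet problem pointwise, independently of $R$. By (\ref{potential}) and (\ref{L2}),
$$|\DD h|\leq C\br^{-2}(|h|+E),\qquad E:=n^{C}\|e\|_\YY.$$
So $\phi=|h|^2+E^2$ satisfies $\DD\phi\geq-C_1\br^{-2}\phi$. On radial functions we have
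$$\DD v=-rv'+O(\ep)(|v''|+|v'|/r).$$
Consider the barrier
$$\Psi=\Big(\frac{1+nr^2}{1+r^2}\Big)^{C_1+2},\qquad1\leq\Psi\leq n^{C_1+2}.$$
For $nr^2\geq2$ and large $n$ it satisfies $r\Psi'\geq(C_1+2)\br^{-2}\Psi$. Also $\ep(|\Psi''|+|\Psi'|/r)\leq C(nr^2)^{-1}\br^{-2}\Psi$. Hence $\DD\Psi<-C_1\br^{-2}\Psi$ when $nr^2\geq R_0$, for a fixed $R_0$.

Therefore $\phi/\Psi$ attains its maximum either at $r=R$ or in $\{|z|^2\leq R_0\}$. On the latter ball, $\DD$ is uniformly elliptic in $z\in\rr^k$ with bounded coefficients. The local maximum principle \cite[Theorem 9.20]{GT} gives $\phi\leq C(\|h\|^2+E^2)$ there. Thus $\sup|h|\leq n^C\|e\|_\YY$. Letting $R\to\infty$, we obtain a bounded solution on all of $M(A)$ with the same estimate.

On $r\leq3$, the Schauder estimates in $\rr^k$ bound the $C^{2,1/2}$ norm of the components at the cost of a power of $n$; near $r=3$ we use the ordinary differential equation below. For $r\geq1$ the components satisfy
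$$\ep h''-c(r)h'=\tilde e,\qquad c(r)\geq c_0r,\quad|\tilde e|\leq n^Cr^{-2}\|e\|_\YY,$$
where $c$ is a scalar function and $c_0>0$. Since $h$ is bounded,
$$h'(r)=-\ep^{-1}\int_r^\infty\exp\Big(-\ep^{-1}\int_r^sc\Big)\,\tilde e(s)\,ds.$$
This bounds $r^3|h'|$, and the equation then bounds $r^2|h''|$. None of the exponents of $n$ depends on $N$.
\end{proof}

\begin{prop}\label{exact}
For large $n$ there is an $\Or(n)$-invariant solution of $\EE(g,V)=0$ on $M(A_*)$ which satisfies $(\ref{close})$. On bounded sets of $y$,
\begin{equation}\label{expansion}
(g,V)=(g_{A_*},\nabla f_0)+\ep(g_1,V_1)+\ep^2(g_2,V_2)+O(\ep^3)
\end{equation}
in $C^2\times C^1$. The components of $(g_1,V_1)$ are smooth and independent of $n$, and those of $(g_2,V_2)$ are bounded in $C^\infty$.
\end{prop}

\begin{proof}
Take $N>2C_0+3$. By (\ref{formal}), Lemma \ref{inverse} and the contraction principle, the map (\ref{map}) has a zero of size $O(\ep^3)$ which depends continuously on $A$. This gives a solution of $\EE(g,V)=\tau(b(A))$ with
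$$\ep^{-1}b(A)=-\beta(A)+\ep b_2(A)+O(\ep^2).$$
Since $\beta'(A_*)$ is invertible, a degree argument gives a zero $A_n$ of $b$, and $A_n=A_*+\ep A_1+O(\ep^2)$. We take the solution with $A=A_n$. It is smooth by elliptic regularity.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}(a)$]
The field $V=\ep\nabla f$ is radial, so $\Ric+\Hess f=ng$. By (\ref{close}), $g$ is complete and its curvature is $O(r^{-2})$. A shrinker with quadratic curvature decay is asymptotically conical \cite{KW15}.

The involution in the introduction is $\iota(X,y)=(X\sigma,-y\sigma)$, where $\sigma\in\Or(k)\setminus\SO(k)$. For $k\geq3$, $\SO(k)$-equivariant components on $\rr^k$ are even and $\Or(k)$-equivariant. So $\iota$ is an isometry.

We have $f_0=\frac12(k+(1-d)r^2)$. Hence, along the zero section, the kernel of $\Hess f$ is exactly the tangent space of the zero section. If $g$ were K\"ahler, then $\Hess f=ng-\Ric$ would be Hermitian, and the zero section would be a compact complex submanifold. This is impossible, since the oriented Grassmannian has $b_2=0$ when $k\geq3$ and $n-k\geq3$.
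\end{proof}

\section{\bf Linear stability of the solitons}\label{linear}

We now prove parts (b) and (c) of Theorem \ref{main}. Suppose that one of them fails for a sequence $n\to\infty$. Then there are tensors $\varphi$ on $\widetilde M_{k,n}$ such that
$$\LL\varphi=\lambda\varphi,\qquad\lambda\geq0,\qquad\dv_f\varphi=0,\qquad(\varphi,\Ric)=0,\qquad\|\varphi\|=1.$$
In case (b), $\varphi$ is also $\iota$-invariant. The tensor $\varphi$ is orthogonal to $\Lie_Zg$ for every compactly supported $Z$. It is also orthogonal to $g=\ep(\Ric+\Hess f)$.

\subsection{Reduction to invariant tensors}
Choose a tangent vector $v$ with $\varphi(v,v)\neq0$. The columns of the $X$-parts of $v$ and of its base point span a subspace of $\rr^n$ of dimension at most $m:=2k$. After applying an element of $\Or(n)$, we may assume that this subspace is fixed pointwise by $\Or(n-m)$. Averaging over $\Or(n-m)$ then does not change $\varphi(v,v)$. So we may assume that $\varphi$ is $\Or(n-m)$-invariant. From now on we work with $p=m+1$ and $A=A_*^{(m)}$.

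Let $e$ be an invariant tensor which is supported in $|Y|<\delta_0$ and has components bounded in $C^1$. We claim that
\begin{equation}\label{pairing}
(\varphi,e)=O(1).
\end{equation}
Indeed, the $\gamma$-component of $e-\gamma_0\chi g$ is $O(|Y|+\ep)$, so this tensor has bounded norm by (\ref{tight}). Moreover $(\varphi,\chi g)=-(\varphi,(1-\chi)g)$ is exponentially small by (\ref{tight}). For the same reason, all terms below which involve derivatives of $\chi$ have exponentially small norm.

Define a linear functional on parameters by
$$c_n(b)=\sqrt n\,(\varphi,\tau(b)).$$
Since $\QQ(\varphi)\leq0$, Lemma \ref{limit} gives a limit $u$ with $\|u\|=1$ and $\QQ_\infty(u)\leq0$. By (\ref{limits}), $u$ is orthogonal to the eigenspaces (i) and (ii). Hence it lies in (iii). It follows that $c_n$ converges to a {\em nonzero} functional $c$.

If $\zeta$ is skew, then $\partial_{[A,\zeta]}g_A$ is a Lie derivative of $g_A$. So it differs from a Lie derivative of $g$ by $O(\ep)$ in $C^1$. By (\ref{pairing}),
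\begin{equation}\label{orbit}
c([A,\zeta])=0\qquad\text{whenever }\zeta^T=-\zeta.
\end{equation}
In case (b), $\iota^*\tau(b)$ is obtained from $\tau(b)$ by changing the sign of the mixed entries of $b$. So in that case $c$ vanishes on all mixed entries.

\subsection{The eigenvalue equation}
We work on the ball $|Y|<\delta_0$. For a parameter $\tilde A$ near $A$, put $\mathbf u(\tilde A)=(g_{\tilde A},\nabla f_0)$. Let $\mathbf u_1=(g_1,V_1)$ be as in (\ref{expansion}). Primes will denote derivatives of $\EE$, $\EE_0$ and $\EE_1$. Define
$$e(\tilde A)=\EE_0'|_{\mathbf u(\tilde A)}\mathbf u_1+\EE_1(g_{\tilde A}).$$
Expanding $\EE(g,V)=0$ to first order in $\ep$ shows that $e(A)=0$.

By (\ref{deturck}),
\begin{equation}\label{E0}
\EE_0'|_{\mathbf u(\tilde A)}(h,Z)=-\tfrac12L_0h+\tfrac12\Lie_{Z-\mathsf w_0(h)}g_{\tilde A},
\end{equation}
where $\mathsf w_0(h)$ is the coefficient of $n$ in the linearized DeTurck field. Lemma \ref{transport}, formula (\ref{gauge}) and Proposition \ref{obstruction} now give
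$$\ell_{\tilde A}(e(\tilde A))=-\beta(\tilde A)+[\tilde A,\zeta(\tilde A)].$$
Here $2\zeta(\tilde A)$ is the skew part of the linear part of $V_1-\mathsf w_0(g_1)$.

For $\tilde A=A$ this vector field is $\Or(m)$-invariant. So its linear part is diagonal, and $\zeta(A)=0$. Differentiate at $A$ in the direction of a parameter $b$. Using $e(A)=0$, we get
\begin{equation}\label{bhat}
\hat b:=\ell_A(\partial_be)=-\beta'(A)b+[A,\partial_b\zeta].
\end{equation}
By Lemma \ref{transport} and (\ref{E0}), there is a pair $\mathbf v=(h,Z)$, with components independent of $n$, such that $\EE_0'\mathbf v+\partial_be=\tau(\hat b)$.

Since $\EE_0(\mathbf u(\tilde A))=0$ for all $\tilde A$, we have $\EE_0'\,\partial_b\mathbf u=0$. So (\ref{expansion}) yields
\begin{equation}\label{quasimode}
\EE'|_{(g,V)}(\partial_b\mathbf u+\ep\mathbf v)=\ep\tau(\hat b)+\ep^2e_2+O(\ep^3),
\end{equation}
where the components of $e_2$ are bounded in $C^1$.

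Because $(g,V)$ is an exact soliton, the left side of (\ref{quasimode}) is $-\frac12\LL(\partial_bg_A+\ep h)$ plus a Lie derivative of $g$. Multiply (\ref{quasimode}) by $\chi$, pair with $\varphi$, and multiply by $\sqrt n$. The Lie derivative drops out. By (\ref{pairing}), (\ref{orbit}) and (\ref{bhat}), we obtain
$$\lambda\big(c_n(b)+o(1)\big)=2\ep\big(c_n(\beta'(A)b)+o(1)\big).$$
Divide by $\lambda+2\ep$ and pass to a subsequence. For some $\vartheta\in[0,1]$ we find
$$\vartheta\,c(b)=(1-\vartheta)\,c(\beta'(A)b)\qquad\text{for all }b.$$
Hence $c$ vanishes on every eigenvector of $\beta'(A)$ with a negative eigenvalue.

In case (b), these eigenvectors and the mixed entries span all parameters, by Lemma \ref{zero}. In case (c), the same is true of these eigenvectors and the commutators in (\ref{orbit}). In both cases $c=0$, which is a contradiction. This completes the proof of Theorem \ref{main}. \qed

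\begin{rmk}
For $k\geq7$ we have $\psi(\frac13)<0$, so $\beta'$ has a positive eigenvalue on the mixed entries. We therefore expect the shrinker on $\widetilde M_{k,n}$ to be unstable for these $k$, but we do not prove this.
\end{rmk}

\section{\bf Stability under the Ricci flow}\label{flow}

In this section we prove Theorem \ref{nonlinear}. The dimension is now fixed. We normalize the shrinker by $\Ric+\Hess f=\frac12g$ and ${\rm scal}+|\nabla f|^2=f$, and we put $\LL=\Delta_f+2\mathring R$. The function $f$ is positive and proper, and $|\nabla^j\Rm|\leq C_jf^{-1-j/2}$. The spaces $L^2$ and $H^1$ are taken with the weight $e^{-f}$.

\subsection{The nonnegative modes}
The identity $\Delta_ff=\frac12\dim M-f$ gives $\int f|h|^2e^{-f}\leq C\|h\|_{H^1}^2$, as in (\ref{tight}). So $\LL$ has discrete spectrum. Let $\mathcal H_+$ be the sum of the eigenspaces with nonnegative eigenvalue. It is finite-dimensional. Write $h=h_++h_-$ for the corresponding orthogonal decomposition. On $\mathcal H_+^\perp$ we have $\LL\leq-4\kappa$ for some $\kappa>0$, and $-(\LL h,h)$ is equivalent to $\|h\|_{H^1}^2$.

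Suppose that $\varphi\in\mathcal H_+$ is orthogonal to $g$ and to $\Lie_Zg$ for all compactly supported $Z$. Then $\dv_f\varphi=0$. Since $\dv_f\LL=(\Delta_f+\frac12)\dv_f$ by \cite{CZ24}, the same holds for each eigencomponent of $\varphi$. By strict stability, $\varphi$ is a multiple of $\Ric$. As $(\Ric,g)>0$, we get $\varphi=0$.

Hence there is a linear map $\xi\mapsto(s_\xi,Z_\xi)$ on $\mathcal H_+$, with $s_\xi\in\rr$ and $Z_\xi$ compactly supported, such that
\begin{equation}\label{onto}
(s_\xi g+\Lie_{Z_\xi}g)_+=\xi.
\end{equation}

\subsection{The background}
Let $g(t)=|t|\phi_t^*g$, $-1\leq t<0$, be the self-similar Ricci flow. Here $\phi_t$ is generated by $\nabla f/|t|$, and $\phi_{-1}={\rm id}$. Put $\rho^2=4|t|\,f\circ\phi_t$. With respect to $g(t)$ we have
\begin{equation}\label{rho}
\rho^2\geq c|t|,\qquad|\partial_t\rho^2|+|\nabla\rho|+|\nabla^2\rho^2|\leq C,\qquad|\nabla^j\Rm|\leq C_j\rho^{-2-j}.
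\end{equation}
Let $\Omega$ be a large regular sublevel set of $f$. Near $\partial\Omega$ the function $\rho$ is bounded below, so $g(t)$ and $\rho$ extend smoothly to $t=0$ there.

Let $X$ be the double of $\Omega$. Extend $g(t)$ from one copy of $\Omega$ to a family of metrics $\bar g(t)$ on $X$, and extend $\rho$ to a positive function. We do this so that both are smooth up to $t=0$ outside the interior of that copy. Then (\ref{rho}) holds on $X$. The tensor $\partial_t\bar g+2\Ric(\bar g)$ vanishes on $\Omega$ and is bounded with all its derivatives. Let $\chi$ be a cutoff function supported in $\Omega$ and equal to $1$ outside a small collar of $\partial\Omega$.

Fix a small $\delta>0$, and then a time $T>0$ which is very small in terms of $\delta$. Constants below do not depend on $\delta$ or $T$. Let $g_0$ be any metric on $X$ in the open set
$$\sum_{j\leq3}T^{j/2}\sup\big|\nabla^j(g_0-\bar g(-T))\big|<\delta^2.$$
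For $|\xi|\leq2\delta$, let $F_\xi$ be the time one map of $\phi_{-T}^*Z_\xi$. This vector field is supported where $\chi=1$. Let $\bar g(t)+h(t)$ be the Ricci--DeTurck flow with background $\bar g(t)$ which equals $(1+s_\xi)F_\xi^*g_0$ at $t=-T$. Put
$$s=\log(T/|t|),\qquad\hat h(s)=|t|^{-1}(\phi_t^{-1})^*(\chi h).$$
Thus $\hat h$ is a tensor on $M$. The initial value of $h$ is $O(\delta)$ in the scaled $C^3$ norm. By (\ref{onto}), $\hat h_+(0)=\xi+O(\delta^2)$.

\subsection{A priori estimates}
Consider a time interval starting at $-T$ on which
\begin{equation}\label{box}
|\hat h_+|\leq\delta e^{-\kappa s},\qquad\sup|h|\leq\delta^{1/2}.
\end{equation}
The standard derivative estimates for the Ricci--DeTurck flow \cite{Shi89} give $|t|^{j/2}|\nabla^jh|\leq C\delta^{1/2}$ for $j\leq2$. In particular the flow can be continued as long as (\ref{box}) holds.

The nonlinear terms of the equation have the form $h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h$. The terms produced by $\chi$ are supported where $f\geq c/|t|$. Hence
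\begin{equation}\label{evolution}
\partial_s\hat h=\LL\hat h+Q,\qquad\|Q\|_{L^2}\leq C\delta^{1/2}\|\hat h\|_{H^1}+\delta^2e^{-\kappa s}.
\end{equation}
The energy $E=-(\LL\hat h_-,\hat h_-)$ satisfies $E'\leq-4\kappa E+\|Q\|^2_{L^2}$ and $E(0)\leq C\delta^2$. For small $\delta$ it follows that
\begin{equation}\label{decay}
\|\hat h\|_{H^1}\leq C\delta e^{-\kappa s},\qquad\|Q\|_{L^2}\leq C\delta^{3/2}e^{-\kappa s}.
\end{equation}

We now improve the second inequality in (\ref{box}). Put $\square=\partial_t-(\bar g+h)^{ij}\nabla_i\nabla_j$. Then
$$\square|h|^2\leq C_1(\rho^{-2}|h|^2+1).$$
By (\ref{rho}), there is a constant $C_2$ such that $\eta=1-4C_1|t|\rho^{-2}$ satisfies $\eta\geq\frac12$ and $\square\eta\geq2C_1\rho^{-2}$ on the region $\rho^2\geq C_2|t|$.

The complement of this region corresponds to a fixed compact subset of $M$. There (\ref{decay}) and the local parabolic maximum principle give $|h|\leq C\delta$. On the region itself, $C_3\delta^2\eta+2C_1(t+T)$ is a supersolution once $2C_1T\leq C_3\delta^2$. For large $C_3$ it dominates $|h|^2$ on the parabolic boundary. Thus $\sup|h|\leq C\delta<\delta^{1/2}$ on all of $X$.

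\subsection{The choice of $\xi$}
We have shown that (\ref{box}) can only fail through its first inequality. Suppose that equality holds there at some time. Since $\LL\geq0$ on $\mathcal H_+$, (\ref{evolution}) and (\ref{decay}) give
$$\frac d{ds}\big(e^{\kappa s}|\hat h_+|\big)\geq\kappa\delta-C\delta^{3/2}>0.$$
So the first time $s(\xi)\geq0$ at which $|\hat h_+|\geq\delta e^{-\kappa s}$ depends continuously on $\xi$ wherever it is finite.

Suppose that it were finite for all $|\xi|\leq2\delta$. Then $\xi\mapsto\hat h_+(s(\xi))/|\hat h_+(s(\xi))|$ would be a continuous map from this ball to the unit sphere of $\mathcal H_+$. On the boundary we have $s(\xi)=0$, so the map is close to $\xi/|\xi|$ there and has degree one. This is impossible.

Hence, for some $\xi$, (\ref{box}) holds for all $t\in[-T,0)$. For this $\xi$ the curvature of $\bar g+h$ is at most $C/|t|$. By (\ref{decay}) and parabolic regularity, $\hat h\to0$ smoothly on compact subsets of $M$. So the corresponding Ricci flow has a Type I singularity at $t=0$, and its rescalings converge to $(M,g)$. Its initial metric is isometric to a constant multiple of $g_0$. The Ricci flow starting at $g_0$ therefore has the same property. This proves Theorem \ref{nonlinear}. \qed

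\end{document}
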